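\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{lemma}[proposition]{\sc Lemma}
\newtheorem{corollary}[proposition]{\sc Corollary}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{\sc Definition}

\theoremstyle{remark}
\newtheorem{remark}[proposition]{\sc Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ame}{\alpha_{\mathrm{me}}}

\begin{document}

\title{Zero-error communication beyond maximally entangled states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical channels are constructed which transmit arbitrarily many messages in one use and without error when assisted by a suitable entangled state, but only a bounded number of messages when assisted by a maximally entangled state of any dimension. The first number grows as a power of the size of the input alphabet. Consequently the entanglement-assisted independence number of a graph is neither equal to the quantum independence number nor bounded by any function of it. A second family of graphs shows that the quantum independence number can also fall short of the integer part of the projective packing number by an arbitrarily large amount.
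\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The number of messages that can be sent without error through one use of a classical channel is the independence number $\alpha(G)$ of its confusability graph. Cubitt, Leung, Matthews and Winter discovered that shared entanglement can raise this number \cite{CLMW1}, \cite{CLMW2}; see also \cite{LMMOR}, \cite{MSS}. The optimum over all entangled states is the {\em entanglement-assisted independence number} $\alpha^*(G)$. The optimum over maximally entangled states and projective measurements is the {\em quantum independence number} $\alpha_q(G)$ of Man\v{c}inska and Roberson \cite{MR}. Whether the restriction ever costs anything, that is whether $\alpha^*=\alpha_q$, has been a standing question of the subject; see \cite{MR}, \cite{CMRSSW}, \cite{LZ}. We answer it by constructing, for every $m\geq 2$, a graph $G_m$ with at most $m^C$ vertices such that
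$$
\alpha^*(G_m)=m, \qquad \alpha_q(G_m)\leq K,
$$
where $C$ and $K$ are absolute constants. The upper bound holds for maximally entangled states with arbitrary measurements. Thus, over a channel with $N$ inputs, maximal entanglement may yield only $O(1)$ bits while another state yields $\Omega(\log N)$ bits. Up to the constants, no larger gap is possible.

Maximally entangled states are known not to be optimal for Hardy's paradox \cite{Har} or for some Bell inequalities \cite{JP}, \cite{VW}. Those results compare probabilities of success, whereas a zero-error code has to succeed always. We bridge the difference by finding a state for which {\em every} outcome of one measurement starts a Hardy-type contradiction.

We also compare $\alpha_q$ with the {\em projective packing number} $\alpha_p$ \cite{MRV}, the upper bound through which $\alpha_q$ is often estimated; see \cite{CHJKM}, \cite{EFF} for recent uses. Here the question is whether $\alpha_q=\lfloor\alpha_p\rfloor$. Non-closure results such as \cite{KPS} bear on the boundary case in which the supremum defining $\alpha_p$ is an integer that is not attained. We show that equality fails by an arbitrarily wide margin, with an explicit packing.

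Section~\ref{sec.codes} fixes the definitions and records the elementary properties of codes. Section~\ref{sec.ladder} describes a graph whose orthogonality constraints can be met exactly with one entangled state, but not even approximately with a maximally entangled one. The main results are proved in the last two sections. Section~\ref{sec.prod} gives a general criterion under which maximal entanglement transmits only boundedly many messages over a product graph. Section~\ref{sec.sep} applies this criterion to obtain the graphs $G_m$ (Proposition~\ref{prop.main}), and then exhibits graphs with $\alpha_q=42r$ and $\alpha_p\geq 43r$ for all $r\geq1$ (Proposition~\ref{prop.pack}).

\subsection*{Notation}
Graphs are finite and simple, and $u\simeq v$ means that the vertices $u$, $v$ are equal or adjacent. We put $[n]=\{1,\ldots,n\}$. Hilbert spaces are complex, non-zero and finite-dimensional. A positive operator is a positive semidefinite one, and a {\em measurement} is a finite family of positive operators with sum $1$. On a Hilbert space $\cH$ we use the normalised trace $\tau=\Tr/\dim\cH$ and the norm $\|X\|_2=\tau(X^*X)^{1/2}$. This norm does not increase when $X$ is multiplied by a contraction. For positive $X$ and $Y$ one has $\tau(XY)\geq 0$, with equality exactly when $XY=0$.

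\section{Codes assisted by entanglement}\label{sec.codes}

The confusability graph of a channel has the inputs as vertices, two of them being adjacent if they can produce the same output. All the quantities studied below depend only on this graph.

\begin{definition}[cf.\ \cite{CLMW2}, \cite{MR}]\label{def.code}
A {\em code} with $s$ messages for a graph $G$ consists of a positive invertible operator $\rho$ on a Hilbert space $\cH$ and measurements $(E_{i,v})_{v\in V(G)}$ on $\cH$, $i\in[s]$, such that
\begin{equation}\label{code}
E_{i,u}\,\rho\, E_{j,v}=0 \qquad \mbox{whenever $i\neq j$ and $u\simeq v$.}
\end{equation}
The code is {\em flat} if $\rho=1$. It is {\em projective} if it is flat and all the $E_{i,v}$ are projections. The largest numbers of messages in a code, a flat code and a projective code are denoted by $\alpha^*(G)$, $\ame(G)$ and $\alpha_q(G)$ respectively.
\end{definition}

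It is immediate that $\alpha(G)\leq\alpha_q(G)\leq\ame(G)\leq\alpha^*(G)$.

\begin{remark}
We recall the operational meaning of Definition~\ref{def.code}. To send message $i$, the sender measures her half of a shared state and feeds the outcome $v$ into the channel. This leaves the receiver with an unnormalised state $\beta_{i,v}$, and $\sum_v\beta_{i,v}$ is his reduced state $\sigma$. It is shown in \cite{CLMW2} that every such family of positive operators arises from some protocol, and that the message can be recovered with certainty if and only if $\beta_{i,u}\beta_{j,v}=0$ for $i\neq j$ and $u\simeq v$. After restriction to the support of $\sigma$, the substitution
$$
\rho=\sigma,\qquad \beta_{i,v}=\sigma^{1/2}E_{i,v}\sigma^{1/2}
$$
turns this condition into \eqref{code}. The normalisation of $\rho$ is irrelevant. Maximally entangled states correspond to scalar $\sigma$, so $\ame(G)$ is the number of messages that can be sent with their help.
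\end{remark}

\begin{definition}[see \cite{MRV}]
A {\em projective packing} of $G$ is a family of projections $(P_v)_{v\in V(G)}$ on a Hilbert space such that $P_uP_v=0$ for adjacent $u$, $v$. Its {\em value} is $\sum_v\tau(P_v)$. The supremum of the values is denoted by $\alpha_p(G)$.
\end{definition}

Given a code and a set of vertices $C$, we write $E_{i,C}=\sum_{v\in C}E_{i,v}$. The following facts are standard.

\begin{lemma}\label{lem.basic}
Consider a code with $s$ messages for $G$.
\begin{enumerate}
\item If $V(G)$ is partitioned into $k$ cliques, then $s\leq k$.
\item If the code is flat and $C$ is a clique, then the operators $E_{i,C}$, $i\in[s]$, have mutually orthogonal ranges, and $\sum_iE_{i,C}\leq 1$.
\item If the code is projective, then the operators $P_v=\sum_iE_{i,v}$ form a projective packing with $\sum_vP_v=s\cdot 1$. In particular $\alpha_q(G)\leq\alpha_p(G)$.
\end{enumerate}
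\end{lemma}
\begin{proof}
Let $C$ be a clique. By \eqref{code}, the support projections $\Pi_i$ of the operators $\rho^{1/2}E_{i,C}\rho^{1/2}\leq\rho$ are mutually orthogonal. For $\rho=1$ this gives (2). In general it gives
$$
\sum_i\Tr(\rho E_{i,C})\leq\sum_i\Tr(\Pi_i\rho)\leq\Tr\rho,
$$
and summation over the $k$ cliques proves (1). Statement (3) follows from \eqref{code} and the fact that projections with sum $1$ are mutually orthogonal.
\end{proof}

Our codes will attain the bound in Lemma~\ref{lem.basic}~(1), with one clique for each message.

\begin{definition}
A {\em partitioned graph} is a graph $B$ together with a partition of its vertices into cliques $C_1,\ldots,C_k$, called {\em blocks}. An edge is {\em external} if its ends lie in different blocks. A {\em strategy} for $B$ is a family $(M_v)_{v\in V(B)}$ of operators on a Hilbert space that restricts to a measurement on every block.
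\begin{enumerate}
\item $B$ is {\em solvable} if there are a strategy and a positive invertible operator $\rho$ such that $M_u\rho M_v=0$ for all external edges $uv$.
\item $B$ has {\em gap} $\eta$, where $0<\eta\leq 1$, if for every strategy, in every dimension, there is an external edge $uv$ with $\tau(M_uM_v)\geq\eta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem.solv}
If $B$ is a solvable partitioned graph with $k$ blocks, then $\alpha^*(B)=k$.
\end{lemma}
\begin{proof}
Put $E_{i,v}=M_v$ for $v\in C_i$, and $E_{i,v}=0$ otherwise. If $i\neq j$, $u\in C_i$, $v\in C_j$ and $u\simeq v$, then $uv$ is an external edge. Hence \eqref{code} holds. The opposite inequality is Lemma~\ref{lem.basic}~(1).
\end{proof}

\section{Ladder graphs}\label{sec.ladder}

For an integer $d\geq2$, the {\em ladder graph} $L_d$ is the partitioned graph with $8d$ vertices
$$
w^a_0,\ w^a_1,\ w^a_2,\qquad u^a_1,\ u^a_2,\qquad y^a_1,\ y^a_2,\ y^a_3, \qquad a\in[d].
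$$
Its $3d+1$ blocks are
\begin{equation}\label{blocks}
\{w_0^1,\ldots,w_0^d\},\qquad \{u^a_1,w^a_1\},\qquad \{u^a_2,w^a_2\},\qquad \{y^a_1,y^a_2,y^a_3\},
\end{equation}
and its external edges are
\begin{equation}\label{edges}
w^a_{j-1}u^a_j\quad (j=1,2), \qquad w^a_{j-1}y^a_j\quad (j=1,2,3).
\end{equation}
No independent set meets all the blocks. Indeed, the choice of $w_0^a$ forces that of $w_1^a$ and then of $w_2^a$, after which none of the $y_j^a$ is available. This chain of implications is modelled on the ladder form of Hardy's paradox \cite{Har}, \cite{BBDH}. The next lemma is its quantitative operator version.

\begin{lemma}\label{lem.gap}
The partitioned graph $L_d$ has gap $(5d)^{-2}$.
\end{lemma}
\begin{proof}
Take a strategy, and let $t$ be the maximum of $\tau(M_uM_v)$ over the external edges. For $0\leq X,Y\leq 1$,
$$
\|XY\|_2^2=\tau(X^2Y^2)\leq\tau(XY^2)\leq\tau(XY).
$$
Hence $\|M_uM_v\|_2\leq\sqrt t$ for every external edge. Fix $a$ and write $W_j$, $U_j$, $Y_j$ for the operators attached to $w^a_j$, $u^a_j$, $y^a_j$. The relations $U_1+W_1=U_2+W_2=Y_1+Y_2+Y_3=1$ imply
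\begin{multline*}
W_0=(W_0Y_1)+(W_0U_1)(Y_2+Y_3)+W_0(W_1Y_2)\\
+W_0(W_1U_2)Y_3+W_0W_1(W_2Y_3).
\end{multline*}
Each of the five summands is a product along an external edge, multiplied by contractions. Therefore $\|W_0\|_2\leq5\sqrt t$. As $a$ varies, the operators $W_0$ add up to $1$, so $1\leq 5d\sqrt t$.
\end{proof}

To solve $L_d$ we need a measurement that rules out one of three given vectors. The following is a special case of a criterion of Caves, Fuchs and Schack \cite{CFS}. We include a proof, by a splitting of the Gram matrix as in \cite{JRS}.

\begin{lemma}\label{lem.excl}
Let $\xi_1,\xi_2,\xi_3\in\cH$ be unit vectors with $|\langle\xi_j,\xi_l\rangle|\leq 1/2$ for $j\neq l$. Then there is a measurement $(Y_1,Y_2,Y_3)$ on $\cH$ such that $Y_j\xi_j=0$ for all $j$.
\end{lemma}
\begin{proof}
For each $h\in[3]$, let $j,l$ be the other two indices. Choose $\xi^h_j,\xi^h_l\in\C^2$ of squared norm $1/2$ and with inner product $\langle\xi_j,\xi_l\rangle$, and put $\xi^h_h=0$. The vectors $\xi_j^1\oplus\xi_j^2\oplus\xi_j^3$ have the same Gram matrix as the $\xi_j$. Hence there is a partial isometry
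$$
J:\cH\longrightarrow\C^2\oplus\C^2\oplus\C^2,\qquad \xi_j\longmapsto\xi_j^1\oplus\xi_j^2\oplus\xi_j^3,
$$
whose initial space is the span of the $\xi_j$. If $\Pi_h$ is the projection onto the $h$-th summand, then $Y_h=J^*\Pi_hJ+\frac13(1-J^*J)$ has the required properties.
\end{proof}

\begin{lemma}\label{lem.ladder}
For $d=2^{32}+2^{20}+1$ the partitioned graph $L_d$ is solvable.
\end{lemma}
\begin{proof}
Put $q=16$, so that $d=q^8+q^5+1$. Let $\rho$ be the diagonal operator on $\C^d$ with eigenvalues $1$, $q$, $q^2$ of multiplicities $q^8$, $q^5$, $1$ respectively. Let $z_1,\ldots,z_d$ be the Fourier basis. All coordinates of $z_a$ have modulus $d^{-1/2}$, hence
$$
\langle\rho^jz_a,\rho^lz_a\rangle=\frac{\mu_{j+l}}{d},\qquad\mbox{where}\quad \mu_n=\Tr\rho^n=q^8+q^{5+n}+q^{2n}.
$$
In particular,
\begin{gather*}
\mu_2>q^8,\qquad \mu_4=18q^8,\qquad \mu_6>q^{12},\\
\mu_3=(2+q^{-2})q^8,\qquad \mu_5=(2+q^{-2})q^{10}.
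\end{gather*}
It follows that
$$
\frac{\mu_3^2}{\mu_2\mu_4},\ \frac{\mu_5^2}{\mu_4\mu_6}<\frac{(2+q^{-2})^2}{18}<\frac14,
\qquad
\frac{\mu_4^2}{\mu_2\mu_6}<\frac{18^2}{q^4}<\frac14 .
$$
Thus, for each $a$, Lemma~\ref{lem.excl} applies to the normalisations of $\rho z_a$, $\rho^2z_a$, $\rho^3z_a$. It provides a measurement $(M_{y^a_j})_{j\in[3]}$ with $M_{y^a_j}\rho^jz_a=0$.

For $j=0,1,2$, let $M_{w^a_j}$ be the projection onto the line $\C\rho^jz_a$. For $j=1,2$, let $M_{u^a_j}=1-M_{w^a_j}$. Since the $z_a$ form an orthonormal basis, every block in \eqref{blocks} now carries a measurement. The range of $\rho M_{w^a_{j-1}}$ is $\C\rho^jz_a$. This line is annihilated by $M_{y^a_j}$ and, if $j\leq2$, by $M_{u^a_j}$. Hence $M_u\rho M_v=0$ on all the edges \eqref{edges}.
\end{proof}

\section{Flat codes for products of partitioned graphs}\label{sec.prod}

We now show that any solvable partitioned graph with a gap gives rise to an unbounded separation of $\alpha^*$ from $\ame$. In this section $B$ denotes a partitioned graph with blocks $C_1,\ldots,C_k$, and $\mathbf c=(c_1,\ldots,c_m)$ denotes a list of words $c_p:[n]\to[k]$.

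The partitioned graph $B(\mathbf c)$ has $m$ blocks
$$
D_p=\{p\}\times C_{c_p(1)}\times\cdots\times C_{c_p(n)},\qquad p\in[m].
$$
Two vertices $(p,x)$ and $(p',x')$ are joined by an external edge if and only if $x_tx'_t$ is an external edge of $B$ for some $t\in[n]$. Note that this condition forces $p\neq p'$. Passing to a sparse part of a graph power is an idea taken from randomised graph products \cite{BS}, \cite{AS}. Here whole blocks are retained, so that solvability survives.

\begin{lemma}\label{lem.tensor}
If $B$ is solvable, then $\alpha^*(B(\mathbf c))=m$.
\end{lemma}
\begin{proof}
Let $(M_v)$ and $\rho$ solve $B$. The operators $M_{(p,x)}=M_{x_1}\otimes\cdots\otimes M_{x_n}$ form a strategy for $B(\mathbf c)$. On an external edge, one tensor factor of $M_{(p,x)}\rho^{\otimes n}M_{(p',x')}$ vanishes. Now apply Lemma~\ref{lem.solv}.
\end{proof}

The upper bound requires the rounding of an approximate measurement to an exact one.

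\begin{lemma}\label{lem.round}
Let $(A_v)_{v\in C}$ be a non-empty finite family of positive operators with sum $S$. There is a measurement $(M_v)_{v\in C}$ such that
$$
\|A_v-M_v\|_2\leq\sqrt2\,\|S-1\|_2\qquad\mbox{for all } v\in C.
$$
\end{lemma}
\begin{proof}
On the support of $S$ put $M_v=S^{-1/2}A_vS^{-1/2}$, and on the kernel of $S$ put $M_v=1/|C|$. This is a measurement, and $A_v=S^{1/2}M_vS^{1/2}$. In an orthonormal eigenbasis of $S$, with eigenvalues $\lambda_g$, the entries of $A_v-M_v$ are $(\sqrt{\lambda_g\lambda_h}-1)(M_v)_{gh}$. Since $\sqrt{\lambda_g\lambda_h}$ lies between $\lambda_g$ and $\lambda_h$,
$$
(\sqrt{\lambda_g\lambda_h}-1)^2\leq(\lambda_g-1)^2+(\lambda_h-1)^2.
$$
Every row and column of the contraction $M_v$ has Euclidean norm at most $1$. Summation over $g$ and $h$ gives $\|A_v-M_v\|_2^2\leq2\|S-1\|_2^2$.
\end{proof}

\begin{proposition}\label{prop.flat}
Suppose that $B$ has gap $\eta$, and put $K=72k^2/\eta^2$. If, for all $p\neq p'$, the words $c_p$ and $c_{p'}$ agree in at most $(1/k+1/K)n$ positions, then
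$$
\ame(B(\mathbf c))\leq K.
$$
\end{proposition}
\begin{proof}
Suppose that $(E_{i,(p,x)})$ is a flat code with $s>K$ messages. We shall average it over the messages and read off a strategy for $B$ from one well-chosen position.

Put $T_p=\sum_iE_{i,D_p}$. By Lemma~\ref{lem.basic}~(2), $0\leq T_p\leq1$, and clearly $\sum_pT_p=s\cdot1$. Consequently
\begin{equation}\label{moments}
\sum_p\tau(T_p^2)\leq s,\qquad \sum_{p,p'}\tau(T_pT_{p'})=s^2,
\end{equation}
and all terms of these sums are non-negative. For $t\in[n]$ and $a\in[k]$ define
$$
S_{t,a}=\frac ks\sum_{p\,:\,c_p(t)=a}T_p .
$$
Since $\sum_aS_{t,a}=k\cdot1$,
$$
\sum_a\|S_{t,a}-1\|_2^2=\sum_a\tau(S_{t,a}^2)-k
=\frac{k^2}{s^2}\sum_{p,p'\,:\,c_p(t)=c_{p'}(t)}\tau(T_pT_{p'})-k .
$$
By \eqref{moments} and the hypothesis on the words, the average of the last expression over $t$ is at most
$$
\frac{k^2}{s^2}\left(s+\Big(\frac1k+\frac1K\Big)s^2\right)-k
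=k^2\Big(\frac1s+\frac1K\Big)=:\delta^2 .
$$
Here $\delta^2<2k^2/K=\eta^2/36$, so $0<\delta<\eta/6<1$. Fix a position $t$ at which the average is not exceeded. Then
\begin{equation}\label{almost}
\|S_{t,a}-1\|_2\leq\delta\qquad\mbox{for all } a\in[k].
\end{equation}

For $v\in V(B)$ set
$$
F_{i,v}=\sum_{(p,x)\,:\,x_t=v}E_{i,(p,x)},\qquad A_v=\frac ks\sum_{i=1}^sF_{i,v}.
$$
Then $0\leq F_{i,v}\leq1$ and $\sum_{v\in C_a}A_v=S_{t,a}$. Let $uv$ be an external edge of $B$. Every vertex of $B(\mathbf c)$ with $t$-th coordinate $u$ is adjacent to every vertex with $t$-th coordinate $v$. As the code is flat, \eqref{code} gives $F_{i,u}F_{j,v}=0$ for $i\neq j$. Therefore
\begin{equation}\label{cross}
\tau(A_uA_v)=\frac{k^2}{s^2}\sum_{i=1}^s\tau(F_{i,u}F_{i,v})\leq\frac{k^2}{s}\leq\delta^2 .
\end{equation}

Apply Lemma~\ref{lem.round} to each block of $B$. In view of \eqref{almost}, the result is a strategy $(M_v)$ with $\|M_v-A_v\|_2\leq\sqrt2\,\delta$. In particular $\|A_v\|_2\leq1+\sqrt2\,\delta$. For every external edge $uv$, the Cauchy--Schwarz inequality and \eqref{cross} yield
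\begin{align*}
\tau(M_uM_v)&=\tau(A_uA_v)+\tau\big((M_u-A_u)M_v\big)+\tau\big(A_u(M_v-A_v)\big)\\
&\leq\delta^2+\sqrt2\,\delta+(1+\sqrt2\,\delta)\sqrt2\,\delta\leq6\delta<\eta .
\end{align*}
This contradicts the assumption that $B$ has gap $\eta$.
\end{proof}

The bound in Proposition~\ref{prop.flat} depends neither on $m$ nor on $n$, and its hypothesis can be met by short words.

\begin{corollary}\label{cor.amp}
Let $B$ be a solvable partitioned graph with $k$ blocks and gap $\eta$. There is a constant $C$ such that, for every $m\geq2$, some graph $G$ with at most $m^C$ vertices satisfies
$$
\alpha^*(G)=m,\qquad \ame(G)\leq72k^2/\eta^2 .
$$
\end{corollary}
\begin{proof}
Let $K=72k^2/\eta^2$ and $n=\lceil K^2\ln m\rceil$. Choose $m$ words independently and uniformly at random. By Hoeffding's inequality, two given words agree in more than $(1/k+1/K)n$ positions with probability at most $\exp(-2n/K^2)\leq m^{-2}$. There are fewer than $m^2$ pairs, so some list $\mathbf c$ satisfies the hypothesis of Proposition~\ref{prop.flat}. By that proposition and Lemma~\ref{lem.tensor}, the graph $G=B(\mathbf c)$ has the stated parameters. It has at most $m|V(B)|^n$ vertices, and $n\leq(K^2+2)\ln m$.
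\end{proof}

\section{Separations from the quantum independence number}\label{sec.sep}

\subsection{Separation from the entanglement-assisted independence number}
In this subsection $d=2^{32}+2^{20}+1$. The ladder graph already distinguishes $\alpha^*$ from all the other parameters.

\begin{proposition}\label{prop.one}
The graph $L_d$ satisfies
$$
\alpha(L_d)=\alpha_q(L_d)=\ame(L_d)=\alpha_p(L_d)=3d,\qquad \alpha^*(L_d)=3d+1 .
$$
\end{proposition}
\begin{proof}
The value of $\alpha^*$ follows from Lemmas~\ref{lem.solv} and \ref{lem.ladder}. The vertices $u^a_1$, $u^a_2$, $y^a_1$, $a\in[d]$, form an independent set of size $3d$. It remains to bound $\ame$ and $\alpha_p$ from above.

Suppose that there is a flat code with $3d+1$ messages. The operators $\sum_iE_{i,C}$, where $C$ runs through the $3d+1$ blocks, are at most $1$ and add up to $(3d+1)\cdot1$. Hence each of them equals $1$. By Lemma~\ref{lem.basic}~(2), all the $E_{i,C}$ are then projections. For fixed $i$ they add up to $1$, so they are mutually orthogonal. Thus $E_{i,u}E_{i,v}=0$ whenever $u$ and $v$ lie in different blocks. Together with \eqref{code}, this shows that $M_v=\sum_iE_{i,v}$ is a strategy with $M_uM_v=0$ on all external edges, contrary to Lemma~\ref{lem.gap}.

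Next take a projective packing on a space of dimension $D$. Fix $a$ and denote by $W_j$, $U_j$, $Y_j$ the ranges of the projections attached to $w^a_j$, $u^a_j$, $y^a_j$. Since $U_1\perp W_0+W_1$ and $U_2\perp W_1+W_2$,
\begin{align*}
\dim W_0+\dim W_1+\dim U_1&\leq D+\dim(W_0\cap W_1),\\
\dim(W_0\cap W_1)+\dim W_2+\dim U_2&\leq D+\dim(W_0\cap W_1\cap W_2).
\end{align*}
The spaces $W_0\cap W_1\cap W_2$, $Y_1$, $Y_2$, $Y_3$ are mutually orthogonal, so their dimensions add up to at most $D$. The sum of these three inequalities shows that the eight vertices with superscript $a$ contribute at most $3$ to the value of the packing.
\end{proof}

The criterion of Section~\ref{sec.prod} turns the advantage of one message into an unbounded one.

\begin{proposition}\label{prop.main}
There are absolute constants $C$ and $K$ such that, for every integer $m\geq2$, there is a graph $G_m$ with at most $m^C$ vertices and
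$$
\alpha^*(G_m)=m,\qquad \alpha_q(G_m)\leq\ame(G_m)\leq K .
$$
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem.gap} and \ref{lem.ladder}, Corollary~\ref{cor.amp} applies to $B=L_d$ with $k=3d+1$ and $\eta=(5d)^{-2}$.
\end{proof}

The proof gives $K=72(3d+1)^2(5d)^4<2^{211}$. We have preferred short arguments to small constants.

The graph $G_m$ has no isolated vertices, so it is the confusability graph of the channel that sends a vertex to a uniformly chosen edge containing it. This is the channel announced in the abstract. In the language of \cite{MR} and \cite{CMRSSW}, for $m>K$ the complete graph on $m$ vertices has an entanglement-assisted homomorphism, but no quantum homomorphism, to the complement of $G_m$. The two notions of homomorphism are therefore different.

\begin{remark}
The ladder graph also defines a nonlocal game. One player receives a block and names a vertex in it. The other receives an external edge and names one of its ends. They lose if the first player has named the other end. Lemma~\ref{lem.ladder} provides a perfect strategy. A perfect strategy with a maximally entangled state would force $M_uM_v=0$ on all external edges for the measurements of the first player, which Lemma~\ref{lem.gap} excludes. No priority is claimed for this consequence: to the best of our recollection, a game with this property is given in a 2026 preprint of O.~Lalonde.
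\end{remark}

\subsection{Separation from the projective packing number}
By Lemma~\ref{lem.basic}~(3), the projections of a packing that comes from a code add up to a scalar. We exploit this by overweighting one vector of a Kochen--Specker set.

Let $\mathcal E$ be the set of two-element subsets of $[7]$. Lison\v{e}k, Badzi\c{a}g, Portillo and Cabello \cite{LBPC} constructed unit vectors $\xi_e\in\C^6$, $e\in\mathcal E$, such that
\begin{equation}\label{seven}
\langle\xi_e,\xi_{e'}\rangle=0\qquad\mbox{whenever } |e\cap e'|=1 .
\end{equation}
Put $e_0=\{6,7\}$. For $r\geq1$, let $H_r$ be the graph with $258r$ vertices
$$
(e,j),\quad e\in\mathcal E,\ 1\leq j\leq12r,\qquad\mbox{and}\qquad (e_0,j),\quad 12r<j\leq18r,
$$
in which $(e,j)$ and $(e',j')$ are adjacent if and only if $|e\cap e'|=1$.

\begin{proposition}\label{prop.pack}
For all $r\geq1$,
$$
\alpha(H_r)=\alpha_q(H_r)=42r,\qquad \alpha_p(H_r)\geq43r .
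$$
\end{proposition}
\begin{proof}
We use the following version for projections of Rosenfeld's bound on almost orthogonal vectors \cite{Ros}.

\begin{lemma}\label{lem.ros}
If $(P_v)$ is a finite family of projections in which any three members include an orthogonal pair, then $\sum_v\tau(P_v)\leq2$.
\end{lemma}
\begin{proof}
Let $T=\sum_vP_v$ and $b=\sum_{u\neq v}\tau(P_uP_v)$. By cyclicity, a product of three members with distinct indices has trace zero. Hence $\tau(T^2)=\tau(T)+b$ and $\tau(T^3)=\tau(T)+3b$, and so
$$
0\leq\tau\big((T-2)^2(T+1)\big)=\tau(T^3)-3\tau(T^2)+4=4-2\tau(T).\qedhere
$$
\end{proof}

By \eqref{seven}, assigning the projection onto $\C\xi_e$ to $(e,j)$ defines a projective packing of value $258r/6=43r$. The vertices with $e\in\{\{1,2\},\{3,4\},e_0\}$ form an independent set of size $42r$.

Suppose that there is a projective code with $s>42r$ messages. Let $(P_{e,j})$ be the associated packing, so that $\sum P_{e,j}=s\cdot1$. Fix $j\leq12r$. For each $h\in[7]$, the vertices $(e,j)$ with $h\in e$ form a clique, and every $(e,j)$ lies in two of these seven cliques. Hence $\sum_eP_{e,j}\leq7/2$. Summing over $j\leq 12r$ we find
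$$
\sum_{j>12r}P_{e_0,j}\geq(s-42r)\cdot1 .
$$
The operator on the left is therefore invertible. It annihilates every $P_{e,j}$ with $|e\cap e_0|=1$, so all these projections vanish.

Only the vertices with $e=e_0$ or $e\subseteq[5]$ remain. The former contribute at most $18r$ to the value of the packing. Among any three two-element subsets of $[5]$, two intersect. By Lemma~\ref{lem.ros}, the latter vertices thus contribute at most $2$ for each $j\leq12r$. Altogether $s\leq18r+24r=42r$, a contradiction.
\end{proof}

\begin{remark}
All the results above concern a single use of a channel. They do not decide whether the asymptotic capacities obtained by regularising $\alpha^*$ and $\alpha_q$ coincide; see \cite{LZ}. Nor do they decide whether the ratio $\alpha_p/\alpha_q$ is bounded.
\end{remark}

\end{document}
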